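\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\title{A Sharp Threshold for Asymmetric Ramsey Properties of Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We write $G\to(H_1,\dots,H_r)$ if every $r$-colouring of the edges of $G$ has, for some $i$, a copy of $H_i$ in colour $i$. The order of magnitude of the threshold for this property in $G(n,p)$ was predicted by Kohayakawa and Kreuter (1997), and their conjecture is now a theorem. We prove that the threshold is sharp for all strictly $2$-balanced graphs containing cycles, and so for every choice of cliques and cycles. If $H_1$ is $2$-balanced and has larger $2$-density than the other graphs, then those may be arbitrary, provided that one of them contains a cycle. We also obtain a sharp threshold for Ramsey's theorem for complete hypergraphs.

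The proof develops the combination of Bourgain's criterion with hypergraph containers that Friedgut, H\`an, Person and Schacht (2016) introduced for van der Waerden's theorem.
\end{abstract}

\maketitle

\section{Introduction}

The study of Ramsey properties of random structures usually proceeds in two stages. One first locates the threshold up to a constant factor, and then asks whether that factor can be removed. To make the second question precise, let $\cA$ be a non-trivial increasing property of $k$-uniform hypergraphs ($k$-graphs) on $[n]$. All properties in this paper are invariant under permutations of the vertices, and they may depend on $n$. The \emph{critical probability} $\hat p=\hat p(n)$ is the density at which the binomial random $k$-graph $G^{(k)}(n,p)$ has $\cA$ with probability $1/2$. The threshold is \emph{sharp} if, for every $\eps>0$, this probability tends to $0$ for $p\le(1-\eps)\hat p$ and to $1$ for $p\ge(1+\eps)\hat p$.

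Let $H_1,\dots,H_r$ be non-empty $k$-graphs without isolated vertices. An $r$-colouring of the edges of $G$ is \emph{good} if there is no $i$ for which it has a copy of $H_i$ in colour $i$. We write $G\to(H_1,\dots,H_r)$ if $G$ has no good colouring. Put
\[
d_k(F)=\frac{e(F)-1}{v(F)-k}\qquad\text{and}\qquad m_k(H)=\max\{d_k(F)\colon F\subseteq H,\ v(F)>k\},
\]
with $m_k(H)=1/k$ for a single edge. We call $H$ \emph{$k$-balanced} if $H$ attains the maximum, and \emph{strictly $k$-balanced} if only $H$ does. For graphs with $m_2(H_1)\ge m_2(H_2)$ let
\[
m_2(H_1,H_2)=\max\Big\{\frac{e(F)}{v(F)-2+1/m_2(H_2)}\colon F\subseteq H_1,\ e(F)\ge1\Big\}.
\]
This number lies between $m_2(H_2)$ and $m_2(H_1)$, and strictly so if these two differ.

For graphs the first stage is complete. R\"odl and Ruci\'nski~\cite{RR} treated the case $H_1=\dots=H_r$, and Kohayakawa and Kreuter~\cite{KK} conjectured the general answer. After partial results such as~\cite{MSSS,KSS,Gug}, the upper bound was proved by Mousset, Nenadov and Samotij~\cite{MNS}. The lower bound was completed by Christoph, Martinsson, Steiner and Wigderson~\cite{CMSW}, building on~\cite{BHH,KSW,KS}.

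\begin{theorem}[\cite{MNS,BHH,KSW,KS,CMSW}]\label{thm:KK}
Let $r\ge2$, let $H_1,\dots,H_r$ be graphs with $m_2(H_1)\ge\dots\ge m_2(H_r)$ and $m_2(H_2)>1$, and set $m=m_2(H_1,H_2)$. There are $c_1>c_0>0$ such that
\[
\lim_{n\to\infty}\PP\big(G(n,p)\to(H_1,\dots,H_r)\big)=
\begin{cases}0,&\text{if }p\le c_0n^{-1/m},\\ 1,&\text{if }p\ge c_1n^{-1/m}.\end{cases}
\]
\end{theorem}

Work on the second stage has concerned the symmetric case. Friedgut and Krivelevich~\cite{FK} dealt with trees, and Friedgut, R\"odl, Ruci\'nski and Tetali~\cite{FRRT} with the triangle in two colours. Friedgut, H\`an, Person and Schacht~\cite{FHPS} brought containers to the subject in their work on van der Waerden's theorem. Their method led to sharp thresholds for strictly $2$-balanced, nearly bipartite graphs in two colours~\cite{SS}, and then for strictly $2$-balanced ``collapsible'' graphs, a class including cliques and cycles, in any number of colours~\cite{FKSS}. We refer to~\cite{Con} for a survey and to~\cite{HHK} for the asymmetric problem for vertex colourings. To our knowledge, sharpness was not known for any pair with $m_2(H_1)>m_2(H_2)>1$, not even for $(K_4,K_3)$. Our main result is the following.

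\begin{theorem}\label{thm:main}
In the setting of Theorem~\ref{thm:KK}, suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $m_2(H_1)>m_2(H_2)$, and every edge of $H_1$ lies in a subgraph $F\subseteq H_1$ with $d_2(F)>m$;
\item[(b)] $m_2(H_1)=m_2(H_2)$, and every $H_i$ with $m_2(H_i)=m$ is strictly $2$-balanced.
\end{enumerate}
Then there is a function $c(n)$ with $c_0\le c(n)\le c_1$ such that for every $\eps>0$
\[
\lim_{n\to\infty}\PP\big(G(n,p)\to(H_1,\dots,H_r)\big)=
\begin{cases}0,&\text{if }p\le(1-\eps)c(n)n^{-1/m},\\ 1,&\text{if }p\ge(1+\eps)c(n)n^{-1/m}.\end{cases}
\]
\end{theorem}

Part~(a) asks nothing further of $H_2,\dots,H_r$. Its condition on $H_1$ holds with $F=H_1$ if $H_1$ is $2$-balanced, and also if $H_1$ attains the maximum defining $m_2(H_1,H_2)$. Together, (a) and (b) cover every tuple of strictly $2$-balanced graphs to which Theorem~\ref{thm:KK} applies. The theorem does not cover all tuples: for instance, it leaves out the pair formed by $K_4$ with a pendant edge and $K_3$. Nor do we show that $c(n)$ converges.

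Part~(a) is a special case of a result in which the colours $2,\dots,r$ are replaced by an arbitrary increasing property. An \emph{$H$-transversal} of a graph $G$ is a spanning subgraph of $G$ that contains an edge of every copy of $H$ in $G$.

\begin{theorem}\label{thm:trans}
Let the graph $H$ and the real number $m$ satisfy:
\begin{enumerate}
\item[(i)] $e(F)<m(v(F)-1)$ for every $F\subseteq H$ with at least one edge;
\item[(ii)] every edge of $H$ lies in a subgraph $F\subseteq H$ with $d_2(F)>m$.
\end{enumerate}
Let $\cP$ be any increasing graph property, and let $\cA$ be the (increasing) property that all $H$-transversals have $\cP$. If $\cA$ has critical probability $n^{-1/m+o(1)}$, then its threshold is sharp.
\end{theorem}

Neither condition can be dropped. If $H=K_3$ and $\cP$ is the property of having an edge, then only (i) fails. If $H=K_2$ and $\cP$ is the property of containing $K_4$, then only (ii) fails. In both examples the threshold is coarse.

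Part~(b) holds in every uniformity. Call a $k$-graph $B$ \emph{$m$-sparse} if $e(B')\le m\,v(B')$ for all $B'\subseteq B$.

\begin{theorem}\label{thm:hyper}
Let $k\ge2$, $r\ge s\ge2$ and $m>1$. Let $H_1,\dots,H_s$ be strictly $k$-balanced $k$-graphs with $m_k(H_i)=m$, and let $m_k(H_i)<m$ for $s<i\le r$. Suppose that no $m$-sparse $k$-graph $B$ satisfies $B\to(H_i,H_j)$ with $i<j\le s$. If the property $G\to(H_1,\dots,H_r)$ has critical probability $\Theta(n^{-1/m})$, then its threshold is sharp.
\end{theorem}

For the complete $k$-graph $K^{(k)}_t$ with $t>k$, the symmetric analogue of Theorem~\ref{thm:KK} holds with $m=m_k(K_t^{(k)})$; see~\cite{FRS,CG} for the upper bound and~\cite{NPSS,Tho} for the lower bound. As we explain in the proof of Theorem~\ref{thm:main}, this supplies the hypotheses of Theorem~\ref{thm:hyper}. So Ramsey's theorem for $K^{(k)}_t$ has a sharp threshold in any number of colours.

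The plan of our proofs is taken from~\cite{FHPS}: a coarse threshold yields many small boosters, containers turn these into a short list of possible shapes for a good colouring, and a second round of random edges rules out each shape. We add two ideas. The first is that Harris' inequality produces boosters on all positions within a set of any fixed size, so that Ramsey's theorem can be applied to them. The second is that, in the setting of Theorem~\ref{thm:trans}, only a forest inside the booster has to be controlled.

\section{Coarse thresholds and rich sets}

We use Bourgain's theorem from the appendix of~\cite{Fri99}, in the strengthened form recorded in~\cite{Fri05} (see also~\cite[Section~2]{FHPS}). For an increasing family $\cA$ of subsets of a finite set $V$, let $\mu(p)=\PP(V_p\in\cA)$, where $V_p$ is the binomial random subset.

\begin{theorem}[Bourgain]\label{thm:B}
For all $C,\tau>0$ there are $K,\delta,\eta,p_0>0$ with the following property. Suppose that $p\le p_0$, $\tau<\mu(p)<1-\tau$ and $p\mu'(p)\le C$. Then with probability at least $\eta$ the set $V_p$ contains a member of
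\[
\{B\subseteq V\colon |B|\le K\text{ and }\PP(V_p\cup B\in\cA)\ge\mu(p)+\delta\}.
\]
\end{theorem}

Given a property $\cA$ and $k$-graphs $B$ and $Z$, we call a set $Y\subseteq[n]$ \emph{rich} if $Z\cup B'\in\cA$ for \emph{every} copy $B'$ of $B$ with $V(B')\subseteq Y$. Subsets of rich sets are rich.

\begin{cor}\label{cor:rich}
Let $\cA$ be an increasing property of $k$-graphs with critical probability $\hat p=n^{-1/m+o(1)}$, and suppose that its threshold is not sharp. Then there are an $m$-sparse $k$-graph $B$, an infinite set of integers $n$, and $p=\Theta(\hat p)$ with the following property.

For every $N\ge v(B)$ there are $\gamma,\eps>0$ such that, for large $n$ in this set and independent $Z=G^{(k)}(n,p)$ and $R=G^{(k)}(n,\eps p)$, every $N$-set $Y\subseteq[n]$ satisfies
\[
\PP(Y\text{ is rich and }Z\cup R\notin\cA)\ge\gamma .
\]
\end{cor}

\begin{proof}
As the threshold is not sharp, there are $\tau,w>0$ and, for infinitely many $n$, an interval $[q,q\exp(w)]$ containing $\hat p$ on which $\tau<\mu<1-\tau$. Let $C=2/w$, and let $t_0$ maximise $\mu(q\exp(t))-Ct$ over $[0,w]$. This function is positive at $0$ and negative on $[w/2,w]$, so $t_0<w/2$. Hence $p=q\exp(t_0)$ satisfies
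\begin{equation}\label{eq:slope}
p\mu'(p)\le C\qquad\text{and}\qquad\mu((1+\eps)p)\le\mu(p)+C\eps\quad\text{for }0<\eps\le w/2 .
\end{equation}
Apply Theorem~\ref{thm:B}. By the first moment method, asymptotically almost surely (a.a.s.) all subgraphs of $Z$ with at most $K$ edges are $m$-sparse. Passing to a subsequence and using the symmetry of $\cA$, we obtain one $m$-sparse $B$ such that $\PP(Z\cup B'\in\cA)\ge\mu(p)+\delta$ for every copy $B'$ of $B$.

Fix an $N$-set $Y$, and let $Z_0$ consist of the edges of $Z$ that are disjoint from $Y$. For a copy $B'$ of $B$ inside $Y$, put
\[
g=\PP(Z\in\cA\mid Z_0)\qquad\text{and}\qquad g'=\PP(Z\cup B'\in\cA\mid Z_0).
\]
Permutations of $Y$ fix $Z_0$, so $g'$ does not depend on the choice of $B'$. There are at most $Q=N^{v(B)}$ such copies, and each event $Z\cup B'\in\cA$ is increasing in the edges that meet $Y$. Harris' inequality therefore gives
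\begin{equation}\label{eq:harris}
\PP(Y\text{ is rich}\mid Z_0)\ge(g')^Q .
\end{equation}
At most a fraction $kN/n$ of all $k$-sets meet $Y$, and all $k$-sets are pivotal for $\cA$ with the same probability. By the Efron--Stein inequality, Russo's formula and~\eqref{eq:slope},
\begin{equation}\label{eq:ES}
\EE\big[g(1-g)\big]\le\sum_{e\cap Y\ne\emptyset}p\,\PP(e\text{ is pivotal})\le\frac{kNC}{n}.
\end{equation}
Since $\EE(g'-g)\ge\delta$, the event $g'-g\ge\delta/2$ has probability at least $\delta/2$. On this event $g'\ge\delta/2$ and $g\le(2/\delta)g(1-g)$. Thus \eqref{eq:harris} and~\eqref{eq:ES} yield
\[
\PP(Y\text{ is rich and }Z\notin\cA)\ge(\delta/2)^{Q+1}-O(1/n).
\]
Let $\gamma=(\delta/2)^{Q+1}/3$ and $\eps=\min\{w/2,\gamma/C\}$. By~\eqref{eq:slope} we have $\PP(Z\notin\cA,\ Z\cup R\in\cA)\le\gamma$, and the corollary follows.
\end{proof}

We shall use the corollary as follows. Suppose that some $N$-sets are declared \emph{admissible}, by a rule depending only on $Z$, and that each $N$-set is admissible with probability at least $1-\gamma/2$. Let $\cY(Z)$ be the family of rich admissible $N$-sets, and let $\zeta=\gamma/(5N!)$. Averaging over $Y$ shows that, for large $n$ in our infinite set,
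\begin{equation}\label{eq:goal}
\PP\big(|\cY(Z)|\ge\zeta n^N\text{ and }Z\cup R\notin\cA\big)\ge\gamma/4 .
\end{equation}

\section{Lemmas and the proofs of the main theorems}

\subsection{Outline of the proofs}

We fix $Z$ with $|\cY(Z)|\ge\zeta n^N$ and show that $Z\cup R\in\cA$ a.a.s., contradicting~\eqref{eq:goal}.

For Theorem~\ref{thm:trans} we find a tree $T$ on $V(B)$ such that the edges of $B\setminus T$, placed in general position, lie in no copy of $H$. If a transversal $X\notin\cP$ of $Z\cup R$ contained a copy of $T$ inside a set of $\cY(Z)$, then $X$ would also meet all copies of $H$ created by the corresponding copy of $B$. This contradicts richness. So $X$ is an independent set in a hypergraph of trees that depends on $Z$ alone, and such sets are covered by $\exp(O(n\log n))$ containers. Ramsey's theorem, applied in each rich set, gives many copies of $H$ outside each container. The probability that $R$ misses all of them is small enough for a union bound.

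In Theorem~\ref{thm:hyper} every colour of an edge of $B$ may be blocked by the colouring of $Z$. As in~\cite{FHPS,SS,FKSS}, we then apply containers to the parts of $Z$ that interact with the boosters. This gives few classes of good colourings, each with a core of edges whose colours are fixed. Ramsey's theorem shows that each core forces the colours of many copies of some $H_i$, and the second round again finishes the proof. The colours of smaller density are handled by containers for $H_i$-free hypergraphs, as in~\cite{NS,Gug}.

\subsection{Lemmas}

Given $m$, we write
\[
\rho(F)=v(F)-e(F)/m,
\]
so that $n^{v(F)}p^{e(F)}=n^{\rho(F)+o(1)}$ for $p=n^{-1/m+o(1)}$. Subgraphs may have isolated vertices. Note that $d_k(F)>m$ is equivalent to $\rho(F)<k-1/m$ when $v(F)>k$.

\begin{lemma}\label{lem:forest}
Let $m>1$. Every $m$-sparse graph $B$ contains a forest $T$ such that $\rho(J)\ge2-1/m$ for every $J\subseteq B\setminus T$ with at least one edge.
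\end{lemma}

This statement was conjectured by Kuperwasser, Samotij and Wigderson~\cite{KSW}, and a version with a pseudoforest is proved in~\cite{CMSW}. We recall that a proof of the conjecture was announced by M.~Yancey in 2026, and we claim no priority for it. Not having been able to consult that work, we give a complete proof in Section~\ref{sec:forest}.

Let $K_Y$ be the complete $k$-graph on $Y$, and let $F[Y]$ be the subgraph of $F$ induced on $V(F)\cap Y$. We call $Y$ \emph{$H$-clean} if $Y$ spans no edge of $Z$ and $\rho(F[Y])\le\rho(F)$ for every copy $F\subseteq Z\cup K_Y$ of a subgraph of $H$.

\begin{lemma}\label{lem:clean}
Fix a $k$-graph $H$ and an integer $N$, and let $p=n^{-1/m+o(1)}$. Then any given $N$-set is a.a.s.\ $H$-clean for $Z=G^{(k)}(n,p)$.
\end{lemma}

The proof is in Section~\ref{sec:typical}. The next lemma is a standard consequence of the container theorem, and we derive it in Section~\ref{sec:containers}.

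\begin{lemma}\label{lem:copies}
Fix $\eta>0$ and a non-empty $k$-graph $F$ without isolated vertices. For every family $\cF$ of copies of $F$ on $[n]$ there are $\exp(O(n^{k-1/m_k(F)}\log n))$ $k$-graphs, called containers, with the following properties. Each container includes at most $\eta n^{v(F)}$ members of $\cF$, and every $k$-graph that includes no member of $\cF$ lies in a container. The implicit constant depends only on $F$ and $\eta$.
\end{lemma}

For the second round we use Janson's inequality~\cite{JLR}. Splitting pairs of overlapping copies according to their intersection gives the following familiar form.

\begin{fact}\label{fact:janson}
For every non-empty $k$-graph $H$ and $\xi>0$ there is $c>0$ such that the following holds. Given at least $\xi n^{v(H)}$ copies of $H$ on $[n]$, the probability that $G^{(k)}(n,q)$ contains none of them is at most
\[
\exp\big(-c\min\{n^{v(F)}q^{e(F)}\colon F\subseteq H,\ e(F)\ge1\}\big).
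\]
\end{fact}

The remaining two lemmas concern the setting of Theorem~\ref{thm:hyper}, where we put $\nu=k-1/m$. For $i\le s$, an \emph{$i$-petal} at a $k$-set $e$ is a set $P\subseteq E(Z)\setminus\{e\}$ such that $P\cup\{e\}$ is a copy of $H_i$. Every petal has at least two edges, because $e(H_i)-1=m(v(H_i)-k)>1$. The \emph{petals of $Y$} are the petals at its $k$-subsets, and $M(Y)$ denotes their union. We call $Y$ \emph{$L$-tame} if
\begin{enumerate}
\item[(T1)] $Y$ spans no edge of $Z$, and for $i\le s$ every copy of $H_i$ in $Z\cup K_Y$ with an edge $e\subseteq Y$ either has all its vertices in $Y$ or meets $Y$ exactly in $e$;
\item[(T2)] distinct petals of $Y$ have no common vertex outside $Y$;
\item[(T3)] $|M(Y)|\le L$.
\end{enumerate}
The petals of an $L$-tame set are edge-disjoint, and subsets of $L$-tame sets are $L$-tame.

\begin{lemma}\label{lem:tame}
Let $p=\Theta(n^{-1/m})$ and $Z=G^{(k)}(n,p)$. For all $N\ge N'\ge k$ and $\gamma>0$ there are $L$ and $\sigma>0$ such that the following hold.
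\begin{enumerate}
\item[(1)] For large $n$, each $N$-set is $L$-tame with probability at least $1-\gamma/2$.
\item[(2)] A.a.s.\ $e(Z)=\Theta(n^\nu)$, and any two distinct edges of $Z$ lie together in $M(Y)$ for at most $n^{N'-\nu-\sigma}$ of the $L$-tame $N'$-sets $Y$.
\end{enumerate}
\end{lemma}

Lemma~\ref{lem:tame} is proved in Section~\ref{sec:typical}. A \emph{list assignment} $\Lambda$ gives each edge of $Z$ a non-empty subset of $[r]$. We call $Y$ \emph{free} for $\Lambda$ if every colouring of $M(Y)$ from these lists extends to a good colouring of $Z$. The extension need not respect the lists.

\begin{lemma}\label{lem:cores}
Given $N'$, $L$, $\sigma$ and $\zeta>0$, there are $\zeta',\sigma'>0$ such that the following holds for large $n$. Let $Z$ satisfy the conclusion of Lemma~\ref{lem:tame}(2). Let $\cY$ be a family of at least $\zeta n^{N'}$ $L$-tame $N'$-sets, each having a petal at every one of its $k$-subsets. Then there is a family of at most $\exp(n^{\nu-\sigma'})$ list assignments such that
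\begin{enumerate}
\item[(i)] every good colouring of $Z$ respects one of them, and
\item[(ii)] for each of them, at least $\zeta'n^{N'}$ members of $\cY$ are free.
\end{enumerate}
\end{lemma}

The edges whose list is a singleton play the role of the cores in~\cite{FHPS}. We prove Lemma~\ref{lem:cores} in Section~\ref{sec:containers}.

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:trans}]
Suppose that the threshold is not sharp, and take $B$ and $p$ from Corollary~\ref{cor:rich}. By adding isolated vertices we may assume $v(B)\ge3$. Condition~(i), applied to a single edge, gives $m>1$. Extend the forest from Lemma~\ref{lem:forest} to a tree $T$ on $V(B)$, which need not be a subgraph of $B$. Then
\begin{equation}\label{eq:BT}
\rho(J)\ge2-1/m\qquad\text{for every }J\subseteq B\setminus T\text{ with at least one edge.}
\end{equation}
Choose $N\ge v(B)$ with $K_N\to(H,T)$, and take $\gamma$ and $\eps$ from the corollary. Declare the $H$-clean sets admissible. By Lemma~\ref{lem:clean}, inequality~\eqref{eq:goal} holds. Fix $Z$ with $|\cY(Z)|\ge\zeta n^N$, and let $\cF$ be the family of copies of $T$ whose vertex set lies in a member of $\cY(Z)$.

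\smallskip
\noindent\emph{Claim. If $X\notin\cP$ is an $H$-transversal of $Z\cup R$, then $X$ includes no member of $\cF$.}
\smallskip

Suppose that $\psi(T)\subseteq X$ for an injection $\psi\colon V(B)\to Y$ with $Y\in\cY(Z)$. The graph $X'=(X\cap Z)\cup\psi(B\cap T)$ is a subgraph of $X$, so $X'\notin\cP$. As $Y$ is rich, $Z\cup\psi(B)\in\cA$, and hence $X'$ is not an $H$-transversal of $Z\cup\psi(B)$. Thus
\[
(Z\setminus X)\cup\psi(B\setminus T)
\]
contains a copy of $H$. Since $Z\setminus X$ is $H$-free, this copy uses an edge of $\psi(B\setminus T)$. By~(ii), that edge lies in a subgraph $F$ of the copy with $\rho(F)<2-1/m$. The set $Y$ spans no edge of $Z$, so all edges of $F[Y]$ belong to $\psi(B\setminus T)$. Now \eqref{eq:BT} gives $\rho(F[Y])\ge2-1/m>\rho(F)$. This is impossible as $Y$ is $H$-clean, and the claim follows.

Apply Lemma~\ref{lem:copies} to $\cF$ with $\eta=\zeta/2$. As $m_2(T)=1$, we obtain $\exp(O(n\log n))$ containers, and they do not depend on $R$. Let $C$ be one of them. At most $\eta n^{v(T)}\cdot n^{N-v(T)}=\zeta n^N/2$ sets in $\cY(Z)$ contain a copy of $T$ lying in $C$. By the choice of $N$, each remaining set in $\cY(Z)$ contains a copy of $H$ with no edge in $C$. Consequently there are at least $\zeta n^{v(H)}/2$ copies of $H$ on $[n]$ with no edge in $C$.

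If $Z\cup R\notin\cA$, then by the claim some container $C$ includes an $H$-transversal of $Z\cup R$. In that case $R$ contains none of the copies just found for $C$. Condition~(i) says that
\[
\kappa=\min\{\rho(F)\colon F\subseteq H,\ e(F)\ge1\}>1 .
\]
Fact~\ref{fact:janson} and the union bound give
\[
\PP(Z\cup R\notin\cA\mid Z)\le\exp\big(O(n\log n)-n^{\kappa-o(1)}\big)=o(1),
\]
uniformly in $Z$. This contradicts~\eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
Let $\cA$ be the property $G\to(H_1,\dots,H_r)$. Suppose that its threshold is not sharp, and take $B$ and $p$ from Corollary~\ref{cor:rich}. Let $h=\max\{v(B),v(H_1),\dots,v(H_r)\}$. By Ramsey's theorem we can choose $N'$ such that every $2^r$-colouring of $K^{(k)}_{N'}$ has a monochromatic $K^{(k)}_h$, and then $N$ such that every $2$-colouring of $K_N^{(k)}$ has a monochromatic $K^{(k)}_{N'}$. Take $\gamma$ and $\eps$ from the corollary, and $L$ and $\sigma$ from Lemma~\ref{lem:tame}. Declare the $L$-tame sets admissible, so that \eqref{eq:goal} holds.

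Fix $Z\notin\cA$ that satisfies $|\cY(Z)|\ge\zeta n^N$ and the conclusion of Lemma~\ref{lem:tame}(2). It suffices to show that $\PP(Z\cup R\notin\cA\mid Z)=o(1)$ uniformly over such $Z$.

\smallskip
\noindent\emph{Claim. Let $W$ be a rich $L$-tame set with $|W|\ge h$, let $\varphi$ be a good colouring of $Z$, and let $i<j\le s$. Then $W$ has an $i$-petal coloured entirely $i$ or a $j$-petal coloured entirely $j$.}
\smallskip

Place a copy of $B$ in $W$. As $B$ is $m$-sparse, we can colour this copy with $i$ and $j$ so that it has no $H_i$ in colour $i$ and no $H_j$ in colour $j$. Since $W$ is rich, the union of this colouring with $\varphi$ is not good. The offending copy is a copy of $H_i$ or $H_j$ that uses edges of both $B$ and $Z$. By~(T1) it consists of one edge inside $W$ and a petal, which proves the claim.

In each $Y\in\cY(Z)$, colour the $k$-sets according to whether they have a petal. By the claim, all $k$-subsets of a monochromatic $N'$-set have petals. We thus obtain a family $\cY$ of at least $\zeta n^{N'}$ rich sets to which Lemma~\ref{lem:cores} applies. For each $i>s$, we also apply Lemma~\ref{lem:copies} to the family of all copies of $H_i$, with $\eta=\zeta'/(2r)$. A \emph{profile} consists of a list assignment $\Lambda$ from Lemma~\ref{lem:cores} and a container $C_i$ for each $i>s$. Since $m_k(H_i)<m$ for $i>s$, there are $\exp(o(n^\nu))$ profiles. Every good colouring of $Z\cup R$ \emph{fits} some profile, in the sense that it respects $\Lambda$ on $Z$ and its $i$-th colour class lies in $C_i$ for every $i>s$.

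Fix a profile. For $i\le s$, call a $k$-set $e$ \emph{$i$-blocked} if there is an $i$-petal at $e$ all of whose edges have the list $\{i\}$. Put
\[
D(e)=\{i\le s\colon e\text{ is not $i$-blocked}\}\cup\{i>s\colon e\in C_i\}.
\]
In a good colouring of $Z\cup R$ that fits the profile, each edge $e$ has a colour from $D(e)$.

Let $Y\in\cY$ be free for $\Lambda$. The petals of $Y$ are edge-disjoint and have at least two edges each. So we can colour $M(Y)$ from the lists in such a way that a petal is monochromatic only if all its lists are the same singleton. Extend this to a good colouring $\varphi$ of $Z$. By the choice of $N'$, there is an $h$-set $W\subseteq Y$ on whose $k$-subsets $D$ takes a constant value $D_W$. The claim, applied to $W$ and $\varphi$, shows that $|D_W\cap[s]|\le1$.

If $D_W$ contains some $i>s$, then $Y$ contains a copy of $H_i$ lying in $C_i$. This happens for at most $r\eta n^{N'}=\zeta'n^{N'}/2$ sets $Y$. For each of the other free sets there is an $i\le s$ with $D_W\subseteq\{i\}$. Hence, for some $i\le s$, there are at least $\zeta'n^{v(H_i)}/(2s)$ copies of $H_i$ on $[n]$ all of whose edges $e$ satisfy $D(e)\subseteq\{i\}$. If $R$ contains one of them, then no good colouring of $Z\cup R$ fits the profile. All subgraphs of $H_i$ with an edge have $\rho\ge\nu$, so by Fact~\ref{fact:janson} the probability that $R$ contains none of them is $\exp(-\Omega(n^\nu))$. A union bound over the profiles completes the proof.
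\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:KK}, the critical probability is $c(n)n^{-1/m}$ with $c_0\le c(n)\le c_1$ for large $n$. It remains to prove sharpness.

In case~(a), apply Theorem~\ref{thm:trans} with $H=H_1$ and with $\cP$ the property $X\to(H_2,\dots,H_r)$. Then $\cA$ is the property $G\to(H_1,\dots,H_r)$. Condition~(ii) is assumed. Condition~(i) holds because every $F\subseteq H_1$ with an edge satisfies
\[
e(F)\le m\big(v(F)-2+1/m_2(H_2)\big)<m(v(F)-1).
\]

In case~(b), apply Theorem~\ref{thm:hyper} with $k=2$, where $s$ is the number of indices $i$ with $m_2(H_i)=m$. By Fact~\ref{fact:janson}, for every $c>0$ a given $m$-sparse $B$ appears in $G^{(k)}(n,cn^{-1/m})$ with probability bounded away from zero. So the lower bound in Theorem~\ref{thm:KK}, applied to the pair $(H_i,H_j)$, excludes $B\to(H_i,H_j)$ for $i<j\le s$. The same argument applies to complete $k$-graphs, with the results quoted after Theorem~\ref{thm:hyper} in place of Theorem~\ref{thm:KK}.
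\end{proof}

\section{Proofs of Lemmas~\ref{lem:clean} and~\ref{lem:tame}}\label{sec:typical}

\begin{proof}[Proof of Lemma~\ref{lem:clean}]
The set $Y$ spans an edge of $Z$ with probability $O(p)$. Let $F\subseteq H$ and $S\subseteq V(F)$. The expected number of embeddings of $F$ into $Z\cup K_Y$ that send exactly the vertices of $S$ to $Y$ is
\[
O\big(n^{v(F)-|S|}p^{e(F)-e(F[S])}\big)\le n^{\rho(F)-\rho(F[S])+o(1)}.
\]
This tends to zero if $\rho(F[S])>\rho(F)$, and there are boundedly many pairs $(F,S)$.
\end{proof}

For Lemma~\ref{lem:tame} we need a crude bound on extension counts.

\begin{fact}\label{fact:ext}
Let $p=\Theta(n^{-1/m})$, and fix $\sigma>0$, a $k$-graph $A$ and a set $S\subseteq V(A)$. Put
\[
\Gamma=\max\{n^{\rho(A)-\rho(A[S'])}\colon S\subseteq S'\subseteq V(A)\}.
\]
Then a.a.s.\ every injection $S\to[n]$ extends to at most $n^\sigma\Gamma$ embeddings of $A$ into $Z$.
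\end{fact}

\begin{proof}
Fix the injection, and let $X$ count its injective extensions that map all edges not contained in $S$ to edges of $Z$. To bound $\EE X^t$ for fixed $t$, choose $t$ extensions one after another. Suppose that the next one sends exactly the set $S'\supseteq S$ to vertices used before. There are $O(n^{v(A)-|S'|})$ such maps, and each requires at least $e(A)-e(A[S'])$ new edges. Hence $\EE X^t=O(\Gamma^t)$ and $\PP(X>n^\sigma\Gamma)=O(n^{-\sigma t})$. Take $t>|S|/\sigma$ and sum over the injections.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tame}]
For $i\le s$, strict balancedness means that every $F\subseteq H_i$ with an edge satisfies
\begin{equation}\label{eq:strict}
\rho(F)\ge\nu,\qquad\text{with equality exactly when }v(F)=k\text{ or }F=H_i.
\end{equation}
In particular $H_i$ has minimum degree at least two, since deleting a vertex of degree one would lower $\rho$ by $1-1/m>0$.

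(1) By Lemma~\ref{lem:clean}, the set $Y$ is a.a.s.\ $H_i$-clean for all $i\le s$, and then \eqref{eq:strict} gives~(T1). The expected number of $i$-petals at a $k$-set is $O(n^{v(H_i)-k}p^{e(H_i)-1})=O(1)$. By Markov's inequality, (T3) fails with probability at most $\gamma/4$ if $L$ is large.

For~(T2), we count pairs of distinct petals $P$ at $e$ and $P'$ at $e'$ that meet $Y$ exactly in $e$ and $e'$ and share a vertex outside $Y$. Let $H'=P'\cup\{e'\}$, and let $F\subseteq H'$ consist of the vertices of $H'$ in $Y\cup V(P)$ and the edges of $H'$ in $P\cup\{e'\}$. Then $F$ has an edge and more than $k$ vertices. If $F=H'$, then $P'\subseteq P$; the bound on the minimum degree gives $e'=e$, and \eqref{eq:strict} gives $P'=P$. So $F\ne H'$ and $\rho(F)>\nu$. The expected number of pairs with a given intersection pattern is therefore $O(n^{\rho(H')-\rho(F)})=o(1)$. This proves~(1).

(2) The estimate for $e(Z)$ follows from Chernoff's bound. Consider the finitely many $k$-graphs $A$ that consist of an edgeless set $Y$ of $N'$ vertices and one or two petals, where each petal meets $Y$ exactly in its own $k$-set and the petals are disjoint outside $Y$. Each such $A$ has $\rho(A)=N'$. We claim that $\rho(A')>\nu$ for every $A'\subseteq A$ with at least two edges.

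Let $y=|V(A')\cap Y|$. Let $\rho_j$ be the number of vertices of $A'$ that lie in the $j$-th petal but not in $Y$, minus $1/m$ times the number of edges of $A'$ in that petal. Then $\rho(A')=y+\sum_j\rho_j$. Adding to the $j$-th part the edge at which its petal sits gives a subgraph of some $H_i$ with $\rho=\rho_j+\nu$. So $\rho_j\ge0$ by~\eqref{eq:strict}, and the claim holds if $y\ge k$. Now let $y\le k-1$. If the $j$-th part has an edge, then \eqref{eq:strict} gives $y+\rho_j\ge\nu$, with strict inequality if it has at least two edges. In particular $\rho_j\ge1-1/m>0$ for such a part. The claim follows, whether one part has two edges or both parts have one.

Choose $\sigma>0$ with $\rho(A')\ge\nu+3\sigma$ in all these cases. An $L$-tame $N'$-set $Y$ with two given edges in $M(Y)$ yields an embedding of some $A$ into $Z$ in which the images of two edges are prescribed. By Fact~\ref{fact:ext}, a.a.s.\ there are $O(n^{N'-\nu-2\sigma})$ such embeddings for every pair of edges.
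\end{proof}

\section{Proofs of Lemmas~\ref{lem:copies} and~\ref{lem:cores}}\label{sec:containers}

The container method is due to Balogh, Morris and Samotij~\cite{BMS} and to Saxton and Thomason~\cite{ST}. We use the following consequence of~\cite[Corollary~3.6]{ST}. Here $\Delta_j(\cH)$ is the largest number of edges of $\cH$ containing $j$ given vertices.

\begin{theorem}[Container theorem]\label{thm:ST}
For all $\ell\ge2$ and $\eta>0$ there are $c,C>0$ with the following property. Let $\cH$ be a non-empty $\ell$-uniform hypergraph, let $0<\tau<c$, and suppose that
\[
\Delta_j(\cH)\le c\,\tau^{j-1}\frac{e(\cH)}{v(\cH)}\qquad\text{for }2\le j\le\ell .
\]
Then there are at most $\exp(C\tau\log(1/\tau)v(\cH))$ vertex sets, each spanning at most $\eta\,e(\cH)$ edges, such that every independent set of $\cH$ lies in one of them.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:copies}]
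If $e(F)=1$ or $|\cF|\le\eta n^{v(F)}$, then a single container suffices. Otherwise regard $\cF$ as an $e(F)$-uniform hypergraph on the $k$-subsets of $[n]$. It has between $\eta n^{v(F)}$ and $n^{v(F)}$ edges. Any $j\ge2$ edges of $F$ span at least $k+(j-1)/m_k(F)$ vertices, so
\[
\Delta_j(\cF)=O\big(n^{v(F)-k-(j-1)/m_k(F)}\big).
\]
Hence Theorem~\ref{thm:ST} applies with $\tau$ a large constant multiple of $n^{-1/m_k(F)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cores}]
For some $\ell$ with $2\le\ell\le L$, the family $\cY_\ell$ of sets $Y\in\cY$ with $|M(Y)|=\ell$ has at least $\zeta n^{N'}/L$ members. We define an $\ell$-uniform hypergraph $\cH$ on $E(Z)\times[r]$. For each $Y\in\cY_\ell$ and each colouring $\chi$ of $M(Y)$ that does not extend to a good colouring of $Z$, it has the edge $\{(f,\chi(f))\colon f\in M(Y)\}$. Every good colouring of $Z$, viewed as a set of pairs, is independent in $\cH$. Moreover,
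\[
v(\cH)=\Theta(n^\nu),\qquad e(\cH)\le r^Ln^{N'},\qquad\Delta_2(\cH)\le r^Ln^{N'-\nu-\sigma}.
\]
Every vertex of a set $Y\in\cY$ lies in an edge of $M(Y)$, since all $k$-subsets of $Y$ have petals and the $H_i$ with $i\le s$ have minimum degree at least two. Therefore each edge of $\cH$ arises from at most $2^{kL}$ sets $Y$.

Let $\zeta'=\zeta/(2L)$ and $\eta=\zeta'2^{-kL}r^{-L}$. If $e(\cH)\le\eta r^Ln^{N'}$, take $V(\cH)$ as the only container. Otherwise, as $\Delta_j(\cH)\le\Delta_2(\cH)$, Theorem~\ref{thm:ST} applies with $\tau=n^{-\sigma/L}$ for large $n$. In both cases we obtain at most $\exp(n^{\nu-\sigma/(2L)})$ containers, each spanning at most $\eta r^Ln^{N'}$ edges.

A container $C$ gives the edge $f$ the list $\{i\colon(f,i)\in C\}$. We discard the containers that produce an empty list, as they include no colouring of $Z$. This proves~(i). If $Y\in\cY_\ell$ is not free, then $C$ spans an edge of $\cH$ arising from $Y$. This happens for at most $2^{kL}\eta r^Ln^{N'}=\zeta'n^{N'}$ sets $Y$, which proves~(ii).
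\end{proof}

\section{Proof of Lemma~\ref{lem:forest}}\label{sec:forest}

We have to find a forest $T\subseteq B$ such that any $u\ge2$ vertices span at most $m(u-2)+1$ edges of $B\setminus T$. Following the approach of~\cite{KSW} for integer $m$, we use the matroid covering theorem~\cite{EF}. It states that the common ground set of two matroids with rank functions $r_1$ and $r_2$ is the union of an independent set of each if and only if $|A|\le r_1(A)+r_2(A)$ for all subsets $A$.

\begin{proof}[Proof of Lemma~\ref{lem:forest}]
Write $m=a+1-\beta$ with $a=\lfloor m\rfloor$ and $0<\beta\le1$. For $u\ge2$ let $f(u)=au-\lambda(u)$, where $\lambda$ is defined as follows.
\begin{enumerate}
\item[(A)] If $\beta>1/2$, then $\lambda(u)=\lceil(2a-2)\beta+1\rceil$.
\item[(B)] If $1/4\le\beta\le1/2$, then $\lambda(u)=\lceil(2a-1)\beta\rceil$.
\item[(C)] If $\beta<1/4$ and $a\ge2$, then $\lambda(u)=\ell$ for $u\le2a+1$ and $\lambda(u)=\ell-1$ for $u\ge2a+2$, where $\ell=\lceil2a\beta\rceil\le a-1$.
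\item[(D)] If $\beta<1/4$ and $a=1$, then $\lambda(u)=0$.
\end{enumerate}
In all cases $\lambda$ is non-increasing and $0\le\lambda\le2a-1$. Let $e_I(U)$ be the number of edges of $I$ inside $U$. Call $I\subseteq E(B)$ \emph{independent} if $e_I(U)\le f(|U|)$ whenever $|U|\ge2$, and call $U$ \emph{tight} for $I$ if equality holds.

\smallskip
\noindent\emph{Step 1: the independent sets form a matroid.}
Let $U$ and $U'$ be incomparable tight sets for an independent set $I$, with $w=|U\cap U'|\ge2$. We claim that $U\cup U'$ is tight. We have
\[
e_I(U\cup U')\ge f(|U|)+f(|U'|)-e_I(U\cap U'),
\]
which settles the claim when $\lambda$ is constant. Consider case~(C). If $w\le2a$, then $e_I(U\cap U')\le\binom w2\le aw-a\le aw-\ell-1$. If $w\ge2a+1$, then $|U|,|U'|\ge2a+2$ and $e_I(U\cap U')\le aw-\ell+1$. Either way the right-hand side is at least $a|U\cup U'|-\ell+1\ge f(|U\cup U'|)$.

So the maximal tight sets $U_1,\dots,U_t$ pairwise share at most one vertex. If $I$ is a maximal independent subset of $A\subseteq E(B)$, then every edge of $A\setminus I$ lies inside some $U_j$. Hence
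\begin{equation}\label{eq:rank}
|A|-|I|=\sum_{j=1}^t\big(e_A(U_j)-f(|U_j|)\big).
\end{equation}
Every independent subset of $A$ omits at least this many edges, so $I$ has maximum size. Thus we have a matroid, whose rank function we denote by $r_2$.

\smallskip
\noindent\emph{Step 2: $B$ is the union of a forest and an independent set.}
We first check that
\begin{equation}\label{eq:f}
f(u)>\Big(1-\frac1m\Big)\min\Big\{\binom u2,\ mu\Big\}\qquad\text{for all }u\ge2 .
\end{equation}
Note that $1-1/m<a/(a+1)$. For $2\le u\le2a+1$ we have
\[
f(u)\ge a(u-2)+1>\frac a{a+1}\binom u2,
\]
because the last inequality holds at both endpoints and the difference is concave in $u$. For $u\ge2a+2$ it suffices that $\lambda(u)<\beta u$, since this means $f(u)>(m-1)u$. In case~(A) we have $\lambda(u)<(2a-2)\beta+2<(2a+2)\beta$, and in cases (C) and~(D) we have $\lambda(u)<2a\beta$. In case~(B) we have $\lambda(u)<(2a-1)\beta+1\le(2a+3)\beta$, which leaves only $u=2a+2$. There $\lambda(u)\le a$ gives $f(u)\ge a(2a+1)=\frac a{a+1}\binom u2$. This proves~\eqref{eq:f}.

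Let $A$ be a non-empty connected set of edges on $v$ vertices. By \eqref{eq:f} and the sparsity of $B$, the $j$-th term in~\eqref{eq:rank} is less than $e_A(U_j)/m$. Hence $|A|-r_2(A)<|A|/m\le v$, and so $|A|\le(v-1)+r_2(A)$. A vertex-disjoint union of independent sets is independent, as $\lambda$ is non-negative and non-increasing. Summing over components, we get $|A|\le r_1(A)+r_2(A)$ for all $A$, where $r_1$ is the rank function of the graphic matroid. The covering theorem now splits $E(B)$ into a forest $T$ and an independent set $I$.

\smallskip
\noindent\emph{Step 3: cases (A), (B) and (C).}
If $2\le u\le2m-1=2a+1-2\beta$, then $\binom u2\le m(u-2)+1$. So we need only consider $u\ge2a$ in case~(A), and $u\ge2a+1$ in cases (B) and~(C). The inequality $f(u)\le m(u-2)+1$ is equivalent to
\[
\lambda(u)\ge2a+1-u+\beta(u-2).
\]
The right-hand side is non-increasing in $u$. Its values at $u=2a$, $2a+1$ and $2a+2$ are $(2a-2)\beta+1$, $(2a-1)\beta$ and $2a\beta-1$. The inequality therefore holds in the required range, and $T$ is as desired.

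\smallskip
\noindent\emph{Step 4: case (D).}
Here $7/4<m<2$, and a set of edges is independent exactly when each of its components has at most one cycle. Since $u\le m(u-2)+1$ for $u\ge4$, it suffices to make $I$ triangle-free. Choose the partition into $T$ and $I$ so that $I$ has as few triangles as possible, and suppose that $x_1x_2x_3$ is a triangle of $I$. Deleting its three edges splits its component of $I$ into three trees, with vertex sets $X_i\ni x_i$.

If two of the $x_i$ lie in different components of $T$, we can move the edge between them to $T$, contrary to minimality. So the three paths in $T$ joining the $x_i$ exist, and they have a common vertex $x$. Choose $i$ with $x\notin X_i$. The path in $T$ from $x_i$ to $x$ has an edge $yz$ with $y\in X_i$ and $z\notin X_i$. If $z\in X_1\cup X_2\cup X_3$, let $j$ be the index with $z\in X_j$; otherwise let $j\ne i$ be arbitrary. The edge $yz$ lies on the path in $T$ from $x_i$ to $x_j$, so $T-yz+x_ix_j$ is a forest.

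In $I-x_ix_j$ the component of $y$ is a tree, so $I-x_ix_j+yz$ is independent. The edge $yz$ creates a cycle only if $z\in X_j$. That cycle passes through $x_1$, $x_2$, $x_3$ and, as $yz\ne x_ix_j$, through a fourth vertex. The new partition thus has fewer triangles. This contradiction completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BMS} J. Balogh, R. Morris and W. Samotij, \emph{Independent sets in hypergraphs}, J. Amer. Math. Soc. 28 (2015), 669--709.

\bibitem{BHH} C. Bowtell, R. Hancock and J. Hyde, \emph{Proof of the Kohayakawa--Kreuter conjecture for the majority of cases}, arXiv:2307.16760.

\bibitem{CMSW} M. Christoph, A. Martinsson, R. Steiner and Y. Wigderson, \emph{Resolution of the Kohayakawa--Kreuter conjecture}, Proc. London Math. Soc. 130 (2025).

\bibitem{Con} D. Conlon, \emph{Combinatorial theorems relative to sparse sets}, arXiv:2608.01525.

\bibitem{CG} D. Conlon and W. T. Gowers, \emph{Combinatorial theorems in sparse random sets}, Ann. of Math. 184 (2016), 367--454.

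\bibitem{EF} J. Edmonds and D. R. Fulkerson, \emph{Transversals and matroid partition}, J. Res. Nat. Bur. Standards 69B (1965), 147--153.

\bibitem{Fri99} E. Friedgut, \emph{Sharp thresholds of graph properties, and the $k$-SAT problem}, with an appendix by J. Bourgain, J. Amer. Math. Soc. 12 (1999), 1017--1054.

\bibitem{Fri05} E. Friedgut, \emph{Hunting for sharp thresholds}, Random Structures Algorithms 26 (2005), 37--51.

\bibitem{FHPS} E. Friedgut, H. H\`an, Y. Person and M. Schacht, \emph{A sharp threshold for van der Waerden's theorem in random subsets}, Discrete Anal. 2016:7.

\bibitem{FK} E. Friedgut and M. Krivelevich, \emph{Sharp thresholds for certain Ramsey properties of random graphs}, Random Structures Algorithms 17 (2000), 1--19.

\bibitem{FKSS} E. Friedgut, E. Kuperwasser, W. Samotij and M. Schacht, \emph{Sharp thresholds for Ramsey properties}, arXiv:2207.13982.

\bibitem{FRRT} E. Friedgut, V. R\"odl, A. Ruci\'nski and P. Tetali, \emph{A sharp threshold for random graphs with a monochromatic triangle in every edge coloring}, Mem. Amer. Math. Soc. 179 (2006).

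\bibitem{FRS} E. Friedgut, V. R\"odl and M. Schacht, \emph{Ramsey properties of random discrete structures}, Random Structures Algorithms 37 (2010), 407--436.

\bibitem{Gug} L. Gugelmann, R. Nenadov, Y. Person, N. \v Skori\'c, A. Steger and H. Thomas, \emph{Symmetric and asymmetric Ramsey properties in random hypergraphs}, Forum Math. Sigma 5 (2017).

\bibitem{HHK} R. Hancock, J. Hyde and M. Kupperschmitt, \emph{Sharp asymmetric vertex-Ramsey properties of graphs}, arXiv:2610.32677.

\bibitem{JLR} S. Janson, T. \L uczak and A. Ruci\'nski, \emph{Random Graphs}, Wiley, 2000.

\bibitem{KK} Y. Kohayakawa and B. Kreuter, \emph{Threshold functions for asymmetric Ramsey properties involving cycles}, Random Structures Algorithms 11 (1997), 245--276.

\bibitem{KSS} Y. Kohayakawa, M. Schacht and R. Sp\"ohel, \emph{Upper bounds on probability thresholds for asymmetric Ramsey properties}, Random Structures Algorithms 44 (2014), 1--28.

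\bibitem{KS} E. Kuperwasser and W. Samotij, \emph{The list-Ramsey threshold for families of graphs}, arXiv:2305.19964.

\bibitem{KSW} E. Kuperwasser, W. Samotij and Y. Wigderson, \emph{On the Kohayakawa--Kreuter conjecture}, Math. Proc. Cambridge Philos. Soc. (2025).

\bibitem{MSSS} M. Marciniszyn, J. Skokan, R. Sp\"ohel and A. Steger, \emph{Asymmetric Ramsey properties of random graphs involving cliques}, Random Structures Algorithms 34 (2009), 419--453.

\bibitem{MNS} F. Mousset, R. Nenadov and W. Samotij, \emph{Towards the Kohayakawa--Kreuter conjecture on asymmetric Ramsey properties}, Combin. Probab. Comput. 29 (2020), 943--955.

\bibitem{NPSS} R. Nenadov, Y. Person, N. \v Skori\'c and A. Steger, \emph{An algorithmic framework for obtaining lower bounds for random Ramsey problems}, J. Combin. Theory Ser. B 124 (2017), 1--38.

\bibitem{NS} R. Nenadov and A. Steger, \emph{A short proof of the random Ramsey theorem}, Combin. Probab. Comput. 25 (2016), 130--144.

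\bibitem{RR} V. R\"odl and A. Ruci\'nski, \emph{Threshold functions for Ramsey properties}, J. Amer. Math. Soc. 8 (1995), 917--942.

\bibitem{ST} D. Saxton and A. Thomason, \emph{Hypergraph containers}, Invent. Math. 201 (2015), 925--992.

\bibitem{SS} M. Schacht and F. Schulenburg, \emph{Sharp thresholds for Ramsey properties of strictly balanced nearly bipartite graphs}, Random Structures Algorithms 52 (2018), 3--40.

\bibitem{Tho} H. Thomas, \emph{Aspects of games on random graphs}, PhD thesis, ETH Z\"urich, 2013.

\end{thebibliography}

\end{document}
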